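\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=28mm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\| #1 \|}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{On the non-concentration of potential energy for supercritical wave systems and the penalty approximation of vectorial convex constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
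We study undamped semilinear wave systems in arbitrary space dimension when the energy controls the potential only in $L^1$. For defocusing powers of any size, including all energy-supercritical ones, we prove a translation invariant a priori bound for the potential energy density in $L(\log L)^{\gamma}$, $\gamma<1/12$. In the supercritical range this gives averaged decay at a rate depending on the solution only through its energy. We then consider vector-valued waves confined to an arbitrary closed convex set, or driven by a singular convex potential, with an arbitrary convex potential on the boundary. For all finite energy data the Moreau--Yosida approximations converge, along subsequences, to a solution of the full variational inequality satisfying the energy inequality. Both results follow from one local estimate for the stress-energy tensor.
\end{abstract}

\section{Introduction}\label{sec:intro}
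For wave equations with a repulsive potential, the energy is often the only coercive quantity at hand. A model system for $u$ with values in $\R^m$ and $x\in\R^d$ is
\begin{equation}\label{model}
\pd_t^2u-\Delta u+\nabla W(u)=h,\qquad W\ge0 .
\end{equation}
If $W$ grows slowly, the Sobolev embedding makes $W(u)$ equi-integrable on bounded energy sets. Otherwise the energy only bounds $W(u)$ in $L^1$, and one has to decide whether it can concentrate on small subsets of space-time. We treat two instances of this question.

The first is the power $W(r)=|r|^{p+1}/(p+1)$ with $p>(d+2)/(d-2)$. Global weak solutions exist \cite{Strauss}, because the force $|u|^{p}$ is of lower order than $W(u)$. The inequality of Morawetz \cite{Morawetz} controls $W(u)$ near one straight world line, but it does not rule out concentration near a large number of them. For Schr\"odinger equations a translation invariant bound is given by the interaction Morawetz inequality \cite{CKSTT}. For waves, the bounds of Tao \cite{Tao} in the energy-critical case and the averaged decay of Lindblad and Tao \cite{LT} for $d=1$ rely on criticality and on the dimension, respectively. Serre's compensated integrability \cite{Serre1} improves the integrability of divergence-free positive tensors, but, as he points out in \cite[\S4.1]{Serre2}, the tensor of the wave equation is not positive. We are not aware of any earlier gain of integrability for $W(u)$ for general solutions in the supercritical range.

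The second is the approximation of the inclusion
\begin{subequations}\label{incl}
\begin{alignat}{2}
\pd_t^2u-\Delta u+\pd F(u)+\pi(u)&\ni f&&\quad\text{in }Q:=(0,T)\times\Omega,\\
\pd_\nu u+\pd F_\Gamma(u)&\ni0&&\quad\text{on }\Sigma:=(0,T)\times\Gamma,\\
u(0)=u_0,\quad \pd_tu(0)&=u_1&&\quad\text{in }\Omega,
\end{alignat}
\end{subequations}
where $\Gamma=\pd\Omega$, the functions $F$ and $F_\Gamma$ are convex and may take the value $+\infty$, and $\pi$ is Lipschitz. Second order inclusions of this kind were proposed by Brezis \cite{Brezis}. Schatzman solved the finite-dimensional problem \cite{Sch78} and that of a string above a concave obstacle \cite{Sch80}, and Maruo \cite{Maruo} gave an abstract theorem that applies to strings. In higher dimensions, Bonetti, Rocca, Scala and Schimperna \cite{BRSS} proved existence for a scalar equation with the strong damping $-\Delta\pd_tu$. Without damping, Bonafini, Novaga and Orlandi \cite{BNO} constructed scalar solutions in a weaker sense, which retains the sign of the reaction but not the complementarity condition. For a scalar obstacle acting only on the boundary we refer to \cite{LS,Kim}.

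The difficulty is to identify the limit of the penalty force. This requires an upper bound for the limit of the indefinite quantity $|\pd_tu|^2-|\nabla u|^2$. For systems there is moreover no order structure, and the reaction has no fixed direction.

In this work we show that in both instances concentration is prevented by the pressure that it would create. The main novelties are a logarithmic gain of integrability for $W(u)$, valid for all $d$ and all $p>1$, and the convergence of the standard penalty method for the system \eqref{incl}, with an arbitrary closed convex constraint in the bulk and an arbitrary convex boundary potential. We do not claim that the logarithm is optimal. For \eqref{incl} we obtain neither uniqueness nor conservation of energy, and $F$ is subject to the condition (A4) below, which every indicator function satisfies.

Several ingredients are borrowed. Testing a divergence-free tensor with a Brenier map is Serre's idea \cite{Serre1}. That concentrations of divergence-free fields must be degenerate is the theme of Bouchitt\'e's vanishing mass conjecture, see Gennaioli and Rindler \cite{GR}. Small Lipschitz fields with prescribed divergence on a singular set are constructed in \cite{DM}, and Lemma \ref{lem:convex} is a convex variant, which we prove in full. We also use the Lipschitz truncation of \cite{AF,FMP} and, near $\Gamma$, a Rellich multiplier in the spirit of \cite{Kim}.

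The paper is organized as follows. Section \ref{sec:formal} explains the mechanism formally, and Section \ref{sec:main} contains the results. The local estimate is proved in Section \ref{sec:local}. It is applied to powers in Section \ref{sec:power} and to \eqref{incl} in Section \ref{sec:exist}. Two lemmas from real analysis are proved in the appendix.

\section{Formal derivation}\label{sec:formal}
Let $d,m\ge1$ and $n:=d+1$. We write $z=(t,x)\in\R^n$, denote by $D$ the space-time gradient, and set $\Box:=\pd_t^2-\Delta$ and $\eta:=\mathrm{diag}(-1,1,\dots,1)$. Indices are raised with $\eta$, and $A:A'=\tr(A^{T}A')$. We put
\[
\LL(u,v):=\pd_tu\cdot\pd_tv-\nabla u:\nabla v,\qquad \LL(u):=\LL(u,u),\qquad e:=|Du|^2+W(u).
\]
With $\xi:=\nabla W(u)$, the stress-energy tensor of \eqref{model} is
\begin{equation}\label{tensor}
\TT:=\mathbb S+\big(\tfrac12\LL(u)-W(u)\big)\eta,\qquad \mathbb S^{\alpha\beta}:=\pd^\alpha u\cdot\pd^\beta u .
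\end{equation}
Note that $\mathbb S\ge0$, $\mathbb S:\eta=-\LL(u)$ and $|\TT|\le Ce$. For $h=0$ the tensor is divergence free, and multiplying \eqref{model} by $u$ gives
\[
\LL(u)-2W(u)=\big(\xi\cdot u-2W(u)\big)+\tfrac12\Box|u|^2 .
\]
The bracket acts as a pressure, and it is nonnegative for superquadratic $W$. If the last term were absent, $\TT$ would be positive semidefinite, and its pressure could not concentrate. That term has no sign, but it is small after averaging over a length on which $u$ oscillates many times. This length varies from point to point. We will take it proportional to the distance from the set where a maximal function of the energy is moderate.

\section{Main results}\label{sec:main}
Let $W\in C^1(\R^m)$ be nonnegative, $U\subset\R^n$ be bounded and open, and $h\in L^2(U)$. We call $u\in H^1(U;\R^m)$ a \emph{regular solution} in $U$ if $W(u)\in L^1(U)$, $\nabla W(u)\in L^2(U)$, and \eqref{model} holds in distributions. Smooth solutions are locally regular. The $L^2$-norm of $\nabla W(u)$ never enters our estimates. For a ball $B\subset\R^n$, the concentric ball with $k$ times the radius is denoted by $kB$.

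We use the following assumptions.
\begin{enumerate}[label=(A\arabic*)]
\item $W(r)=\omega(|r|)$, where $\omega\in C^1([0,\infty))$ is convex and nonnegative, and $q\,\omega(s)\le s\,\omega'(s)\le q'\omega(s)$ for some $2<q\le q'<\infty$.
\item $\Omega\subset\R^d$ is a bounded domain of class $C^2$, and $0<T<\infty$.
\item $F,F_\Gamma:\R^m\to[0,\infty]$ are convex and lower semicontinuous, and $F(0)=F_\Gamma(0)=0$.
\item For each $\tau\in(0,1)$ there is $C_\tau$ such that $F((1-\tau)r)\le C_\tau(1+|r|^2)$ for all $r\in D(F):=\{F<\infty\}$.
\item $\pi:\R^m\to\R^m$ is Lipschitz continuous and $f\in L^2(Q)$.
\item $u_0\in H^1(\Omega)$, $u_1\in L^2(\Omega)$, $F(u_0)\in L^1(\Omega)$ and $F_\Gamma(u_0)\in L^1(\Gamma)$.
\end{enumerate}

\begin{remark}
Condition (A1) holds for $|r|^{p+1}/(p+1)$ with any $p>1$. Condition (A4) holds for the indicator function of every closed convex set containing $0$, which may be unbounded or have empty interior. It also holds whenever $D(F)$ is bounded and has $0$ in its relative interior, however singular $F$ may be. Examples are balls, simplices, the cone of positive semidefinite matrices and logarithmic potentials. The choice of $F_\Gamma$ covers Dirichlet, Neumann, Robin and Signorini conditions. Neither of $F$, $F_\Gamma$ has to dominate the other.
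\end{remark}

\subsection{Higher integrability}
\begin{thm}[Non-concentration]\label{thm:log}
Assume (A1). Let $u$ be a regular solution with $h=0$ in a ball $2B$, and let $\bar e$ be the mean value of $e$ on $2B$. Then, for all $\lambda\ge2$,
\begin{equation}\label{log}
\int_{B\cap\{W(u)>\lambda\bar e\}}W(u)\,dz\le\frac{C}{(\log\lambda)^{1/12}}\int_{2B}e\,dz,
\end{equation}
where $C$ depends only on $d,m,q,q'$. Consequently, if $\bar e>0$ and $0<\gamma<1/12$,
\begin{equation}\label{log2}
\int_BW(u)\log^\gamma\Big(2+\frac{W(u)}{\bar e}\Big)dz\le C_\gamma\int_{2B}e\,dz .
\end{equation}
\end{thm}

By Vitali's theorem, regular solutions of $\Box u+|u|^{p-1}u=0$ with bounded energy therefore form a precompact set in $L^{p+1}_{\rm loc}$ of space-time, for every $p>1$.

\begin{cor}[Uniform decay]\label{cor:decay}
Let $d\ge3$, $p>\frac{d+2}{d-2}$ and $T\ge2$. Let $u$ be a locally regular solution of $\Box u+|u|^{p-1}u=0$ in $(0,T)\times\R^d$ with $\int_{\R^d}e\,dx\le E$ for a.e.\ $t$. Then
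\[
\frac1T\int_0^T\!\!\int_{\R^d}|u|^{p+1}\,dx\,dt\le\frac{C(d,m,p,E)}{(\log T)^{1/12}} .
\]
\end{cor}

No localization of the data is assumed here.

\begin{remark}
The constant in \eqref{log} is uniform for the truncated potentials given by $\omega_k'(s)=\min(s^p,k^{p+1-q}s^{q-1})$ with $2<q<p+1$, which can be used to construct weak solutions. The restriction $q>2$ is necessary. For $W(r)=\mu^2|r|^2/2$, the solution with data $(\phi/\mu,0)$ satisfies $\mu u-\phi\cos\mu t\to0$ as $\mu\to\infty$, and $\phi$ may be arbitrarily concentrated.
\end{remark}

\subsection{Weak solutions of the constrained system}
Set $\Psi(v):=\int_QF(v)+\int_\Sigma F_\Gamma(v)$. A \emph{weak solution} of \eqref{incl} is a function
\[
u\in\mathbb X:=L^\infty(0,T;H^1(\Omega))\cap W^{1,\infty}(0,T;L^2(\Omega))
\]
with $u(0)=u_0$ and $\Psi(u)<\infty$, such that
\begin{equation}\label{VI}
\int_Q\LL(u,\zeta)+\int_Q(f-\pi(u))\cdot\zeta+\int_\Omega u_1\cdot\zeta(0)\le\Psi(u+\zeta)-\Psi(u)
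\end{equation}
for all $\zeta\in H^1(Q;\R^m)$ with $\zeta(T)=0$. Thus the reaction is a subgradient of $\Psi$ in a space-time duality, as in \cite{BRSS}. The velocity may jump at impacts, and so $u_1$ is imposed through \eqref{VI}.

If $F$ is the indicator function of $K$, then $\xi:=f-\pi(u)-\Box u$ satisfies $\langle\xi,\chi(v-u)\rangle\le0$ for all $K$-valued $v\in H^1(Q)$ and all $0\le\chi\in C_c^\infty(Q)$. This says that the reaction is normal to $K$ at $u$, and it includes the complementarity condition.

Let $F_\eps$ and $F_{\Gamma,\eps}$ be the Moreau--Yosida regularizations of $F$ and $F_\Gamma$. The penalized problem is
\begin{equation}\label{pen}
\Box u_\eps+\nabla F_\eps(u_\eps)+\pi(u_\eps)=f\ \text{ in }Q,\qquad \pd_\nu u_\eps+\nabla F_{\Gamma,\eps}(u_\eps)=0\ \text{ on }\Sigma,
\end{equation}
with initial data $(u_0,u_1)$. A Dirichlet condition is thereby replaced by a Robin condition, as in the boundary penalty method \cite{Babuska,CFL}. We write
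\[
\mathsf E(u,v):=\int_\Omega\Big(\tfrac12|v|^2+\tfrac12|\nabla u|^2+F(u)\Big)+\int_\Gamma F_\Gamma(u).
\]

\begin{thm}[Convergence of the penalty method]\label{thm:exist}
Assume (A2)--(A6), and let $u_\eps$ be the solutions of \eqref{pen} described in Section \ref{sec:scheme}. Every sequence $\eps\to0$ has a subsequence along which $u_\eps$ converges weakly-* in $\mathbb X$. Each such limit $u$ is a weak solution of \eqref{incl}, and for a.e.\ $t\in(0,T)$,
\begin{equation}\label{energy}
\mathsf E(u(t),\pd_tu(t))\le\mathsf E(u_0,u_1)+\int_0^t\!\!\int_\Omega(f-\pi(u))\cdot\pd_tu .
\end{equation}
\end{thm}

\section{A local pressure estimate}\label{sec:local}
In this section $C$ and $c$ are positive constants depending only on $d$ and $m$.

\subsection{Two preliminary lemmas}
\begin{lemma}\label{lem:id}
Let $u$ be a regular solution in $U$. Then
\begin{align}
\int_U\xi\cdot v&=\int_U\big(\LL(u,v)+h\cdot v\big)&&\text{for all }v\in H^1_0(U;\R^m),\label{weak}\\
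\Big|\int_U\TT:DX\Big|&\le\int_U|h||Du||X|&&\text{for all Lipschitz }X:\overline U\to\R^n\text{ vanishing on }\pd U.\label{stress}
\end{align}
\end{lemma}
\begin{proof}
The first identity is the equation. For smooth $u$, the divergence of $\mathbb S+\frac12\LL(u)\eta$ has components $-\Box u\cdot\pd^\beta u$. By mollification this remains true when $u\in H^1$ and $\Box u\in L^2$. Since $u$ is absolutely continuous on almost every line parallel to an axis, $\pd^\beta W(u)=\xi\cdot\pd^\beta u\in L^1$. Hence $\pd_\alpha\TT^{\alpha\beta}=-h\cdot\pd^\beta u$, which gives \eqref{stress} for compactly supported $X$. In general we multiply $X$ by $\min\{1,(\dist(\cdot,\pd U)/s-1)_+\}$ and let $s\to0$. The gradients of these fields are uniformly bounded and converge a.e.\ to $DX$.
\end{proof}

\begin{lemma}\label{lem:matrix}
Let $0<\sigma\le\frac12$. On the set of symmetric $n\times n$ matrices with $\sigma I\le A\le2I$ there is a function $b$, with $0\le b\le 2$ and Lipschitz constant at most $C\sigma^{-1/2}$, such that
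\[
A+b(A)\eta\ge0,\qquad\text{and}\qquad b(A)+\tfrac12\eta:A\ge c\sqrt\sigma\quad\text{if }\tr A\ge\tfrac12 .
\]
\end{lemma}
\begin{proof}
The matrix $H:=A^{1/2}\eta A^{1/2}$ has the signature of $\eta$. Denote its eigenvalues by $-\alpha_0<0<\alpha_1,\dots,\alpha_d$, and set $b(A):=\alpha_0$. The square root is $C\sigma^{-1/2}$-Lipschitz on $\{A\ge\sigma I\}$, and hence so is $b$. Since $\eta^{-1}=\eta$, we have
\[
A+b\eta=A^{1/2}(I+bH^{-1})A^{1/2}\ge0 .
\]
Moreover $\eta:A=\tr H$, so that $b+\frac12\eta:A=\frac12\sum_{i=0}^d\alpha_i\ge\frac12\norm H$. If $\tr A\ge\frac12$, then $A$ has a unit eigenvector $v$ with eigenvalue $\mu\ge1/(2n)$, and $|Hv|=\sqrt\mu\,|A^{1/2}\eta v|\ge\sqrt{\mu\sigma}$.
\end{proof}

\subsection{The estimate}
\begin{prop}\label{prop:key}
Let $B$ be a ball of radius $\rho$ and $u$ a regular solution in $3B$. Let $O\subset\R^n$ be open, put $\delta:=\dist(\cdot,\R^n\setminus O)$, and suppose that $|O\cap3B|\le\theta|B|$ with $\theta\le\frac12$. Let $w\in H^1(3B;\R^m)$ vanish a.e.\ outside $O$, with $w/\delta\in L^2(O\cap3B)$, and set
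\[
\PP:=\xi\cdot w-2W(u).
\]
Then, for all $\sigma\in(0,\frac12]$ and $\Lambda\ge0$,
\begin{equation}\label{key}
\sqrt\sigma\int_{O\cap B}\PP_+\le C\Big(\int_{O\cap3B}\PP_-+R_1+R_2\Big),
\end{equation}
where
\begin{align*}
R_1&:=(\sigma+\theta^{1/n})\int_{3B}e+\int_{3B\setminus O}(e-\Lambda)_++\theta^{1/n}\Lambda|B|+\theta^{1/n}\rho\int_{3B}|h||Du|,\\
R_2&:=\sigma^{-3/2}\int_{O\cap3B}|Du|\Big(\frac{|w|}{\delta}+|D(u-w)|\Big)+\int_{3B}|h||w| .
\end{align*}
\end{prop}

\begin{proof}
We may assume that $S:=O\cap3B$ is not empty. For $z\in2B$ we have $\delta(z)<\rho$, since otherwise $S$ would contain a ball of radius $\rho$. Fix $\chi\in C_c^\infty(2B)$ with $0\le\chi\le1$, $\chi=1$ on $B$ and $|D\chi|\le C/\rho$.

\paragraph{Step 1: the test field.} Lemma \ref{lem:convex} gives a convex function $\varphi\in C^{1,1}(\R^n)$ with
\[
0\le D^2\varphi\le I,\qquad|D\varphi|\le C\theta^{1/n}\rho,\qquad\tr D^2\varphi\ge\tfrac12\ \text{ a.e.\ in }S .
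\]
Let $\varrho$ be a smooth probability density supported in the unit ball, and define
\[
Y(z):=\int D\varphi(z+\sigma\delta(z)y)\varrho(y)\,dy,\qquad A(z):=\sigma I+\int D^2\varphi(z+\sigma\delta(z)y)\varrho(y)\,dy,
\]
the latter for $z\in O$. The field $Y$ is Lipschitz and $|Y|\le C\theta^{1/n}\rho$. Outside $O$ we have $Y=D\varphi$, and hence $DY=D^2\varphi$ almost everywhere there. In $O$, the bound $|D\delta|\le1$ and differentiation of the kernel give
\begin{equation}\label{A}
|DY-A|\le C\sigma,\qquad\sigma I\le A\le2I,\qquad|DA|\le\frac{C}{\sigma\delta}.
\end{equation}
For $z\in O\cap2B$ the ball of radius $\sigma\delta(z)$ about $z$ lies in $S$, so that $\tr A(z)\ge\frac12$.

\paragraph{Step 2: the stress identity.} We take $X=\chi Y$ in \eqref{stress}. The term containing $D\chi$ is at most $C\theta^{1/n}\int_{3B}e$. By convexity,
\[
\int\chi|D^2\varphi|\le C\int\chi\tr D^2\varphi=-C\int D\chi\cdot D\varphi\le C\theta^{1/n}|B| .
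\]
Writing $e\le(e-\Lambda)_++\Lambda$, we see that the contribution of $3B\setminus O$ is at most $CR_1$. Together with \eqref{A} this yields
\begin{equation}\label{step2}
\int_O\chi\,\TT:A\le CR_1 .
\end{equation}
In $O$ let $b:=b(A)$ be given by Lemma \ref{lem:matrix}, and set $a:=\eta:A$ and $\zeta:=\chi(b+a/2)$. Since $\mathbb S\ge0$, we have $\mathbb S:A\ge-b\,\mathbb S:\eta=b\LL(u)$. Hence \eqref{tensor} and \eqref{step2} imply
\begin{equation}\label{step2b}
\int_O\big(\zeta\LL(u)-\chi aW(u)\big)\le CR_1 .
\end{equation}
By Lemma \ref{lem:matrix}, \eqref{A} and the bound $\delta<\rho$ on $2B$,
\begin{equation}\label{zeta}
0\le\zeta\le C,\qquad|D\zeta|\le C\sigma^{-3/2}/\delta\ \text{ in }O,\qquad\zeta\ge c\sqrt\sigma\ \text{ in }O\cap B .
\end{equation}

\paragraph{Step 3: the Lagrangian.} The function $\zeta w$, extended by zero, belongs to $H^1_0(3B)$. Indeed, since $w/\delta\in L^2$, it is the limit in $H^1$ of $\min\{1,(\delta/s-1)_+\}\zeta w$ as $s\to0$. We use it in \eqref{weak} and write $\LL(u,w)=\LL(u)-\LL(u,u-w)$. By \eqref{zeta},
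\[
\Big|\int_O\zeta\,\xi\cdot w-\int_O\zeta\LL(u)\Big|\le CR_2 .
\]
Finally,
\[
\zeta\,\xi\cdot w-\chi aW(u)=\zeta\PP+2\chi bW(u)\ge\zeta\PP .
\]
Thus \eqref{step2b} gives $\int_O\zeta\PP\le C(R_1+R_2)$, and \eqref{key} follows from \eqref{zeta}.
\end{proof}

\section{Higher integrability}\label{sec:power}
Constants now depend also on $q$ and $q'$. The substitution $z\mapsto z_0+\rho z$ replaces $W$ by $\rho^2W$ and leaves (A1) and \eqref{log} unchanged. So we may assume that $B$ is the unit ball and that $\EE:=\int_{2B}e>0$.

\subsection{Truncation}
Let $\bar u$ be the mean of $u$ on $2B$. Take $\vartheta\in C_c^\infty(2B)$ with $0\le\vartheta\le1$ and $\vartheta=1$ on $\frac32B$, and set
\[
v:=\bar u+\vartheta(u-\bar u),\qquad G^2:=|Dv|^2+\one_{2B}\,e .
\]
Poincar\'e's inequality gives $\int G^2\le C\EE$. Convexity and Jensen's inequality give $W(v)\le G^2+\bar e$. Let $\kappa$, $g$ and $O_L=\{g>L\}$ be as in Lemma \ref{lem:trunc}. Then $e\le g^2$ a.e.\ in $2B$, $\int g^2\le C\EE$ and $|O_L|\le C\EE/L^2$. We fix $L_0:=C_0\EE^{1/2}$, with $C_0$ so large that $L_0^2\ge\bar e$ and $O_{L_0}$ contains no ball of radius $1/2$.

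For $L\ge L_0$ let $y$ be the truncation of $v$ at level $L$, and put $w:=v-y$. Let $z\notin O_L$. On balls shrinking to $z$, the function $v$ tends to $v^*(z)$ in mean, while the averages of $G^\kappa$ are at most $L^\kappa$. Hence $W(v^*(z))^{\kappa/2}\le L^\kappa+\bar e^{\kappa/2}$. Since $|y|\le\sup|v^*|$, it follows that $W(y)\le CL^2$ everywhere.

For $0<\tau<1$, the monotonicity of $\omega'$ and (A1) give
\[
|\xi||y|\le\tau|u|\,\omega'(|u|)+|y|\,\omega'(|y|/\tau)\le\tau\,\xi\cdot u+C_\tau W(y).
\]
We fix $\tau$ with $(1-\tau)q>2$. In $\frac32B$ we have $w=u-y$, and therefore
\begin{equation}\label{Plow}
\PP=\xi\cdot w-2W(u)\ge cW(u)-CL^2\qquad\text{in }\tfrac32B .
\end{equation}

\subsection{Estimate between two levels}
Let $\sigma\in(0,\frac12]$ and $K:=C_1\sigma^{-n}$, with $C_1\ge2$ to be chosen. Let $L'\ge L_0$ and $L:=KL'$. Cover $O_{L'}$ by Whitney balls $B_j$ with centres $z_j$ and radii $\rho_j=\dist(z_j,\R^n\setminus O_{L'})/6$, so that the balls $3B_j\subset O_{L'}$ have bounded overlap. We keep only those that meet $B$. For these, $3B_j\subset\frac32B$.

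There is a point $\bar z_j\notin O_{L'}$ at distance $6\rho_j$ from $z_j$. Comparing with balls centred at $\bar z_j$, we see that the mean of $G^\kappa$ is at most $C(L')^\kappa$ on $4B_j$, and also on every ball of radius at least $\rho_j$ centred in $3B_j$. If $C_1$ is large, it follows that $O_L\cap3B_j\subset\{M(\one_{4B_j}G^\kappa)>L^\kappa\}$. The weak type inequality for $M$ and $\kappa\ge1$ then give, for $C_1$ large enough,
\[
|O_L\cap3B_j|\le CK^{-\kappa}|B_j|\le\sigma^n|B_j| .
\]
We apply Proposition \ref{prop:key} in each $B_j$, with $O=O_L$, $\theta=\sigma^n$ and $\Lambda=0$, and sum over $j$. Using \eqref{Plow}, the bound $|D(u-w)|=|Dy|\le CL$, and \eqref{hardy}, we obtain
\begin{equation}\label{two}
\sqrt\sigma\int_{O_L\cap B}W(u)\le C\Big(\sigma\EE+L^2|O_L|+\int_{O_{L'}\setminus O_L}g^2+\sigma^{-3/2}\EE^{1/2}\big(L^2|O_L|\big)^{1/2}\Big).
\end{equation}

\subsection{Choice of the level}
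Let $L_i:=K^iL_0$ and $N:=\lceil\sigma^{-5}\rceil$. Since $K\ge2$, we have $\sum_iL_i^2\one_{\{g>L_i\}}\le2g^2$, and so
\[
\sum_{i=1}^N\Big(L_i^2|O_{L_i}|+\int_{O_{L_{i-1}}\setminus O_{L_i}}g^2\Big)\le3\int g^2\le C\EE .
\]
One of the summands is at most $C\sigma^5\EE$. We use \eqref{two} with $L'=L_{i-1}$ and $L=L_i$ for this index. As $O_{L_N}\subset O_{L_i}$, we find
\[
\int_{B\cap\{W(u)>L_N^2\}}W(u)\le\int_{O_{L_i}\cap B}W(u)\le C\sqrt\sigma\,\EE .
\]
Moreover $\log(L_N^2/\bar e)\le C+2N\log K\le C_2\sigma^{-6}$. For large $\lambda$ the choice $\sigma=(C_2/\log\lambda)^{1/6}$ gives \eqref{log}, and for the remaining $\lambda$ the inequality is trivial. Applying \eqref{log} with $\lambda=\exp(2^j)$, multiplying by $2^{j\gamma}$ and summing over $j\ge0$ gives \eqref{log2}. This proves Theorem \ref{thm:log}.

\subsection{Uniform decay}
Let $\rho:=\sqrt T/8$. The two slabs of thickness $2\rho$ at the ends of $(0,T)$ contribute at most $CE\sqrt T$ to $\iint|u|^{p+1}$. Cover the rest by balls of radius $\rho$ whose doubles lie in $(0,T)\times\R^d$ and have bounded overlap. On each double, $\bar e\le CET^{-d/2}$. By \eqref{log} with $\lambda=T$, the set where $|u|^{p+1}>CET^{1-d/2}$ contributes at most $CET(\log T)^{-1/12}$. On its complement we use $p+1>2^*:=2d/(d-2)$ and Sobolev's inequality, and obtain at each time the bound
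\[
C\big(ET^{1-d/2}\big)^{1-2^*/(p+1)}E^{2^*/2}.
\]
This decays like a power of $T$, and Corollary \ref{cor:decay} follows.

\section{Existence for the constrained system}\label{sec:exist}

\subsection{Approximation scheme}\label{sec:scheme}
Let $J_\eps:=(I+\eps\pd F)^{-1}$. We recall from \cite{Brezis} that $\nabla F_\eps=(I-J_\eps)/\eps$ is Lipschitz, that $\nabla F_\eps(r)\in\pd F(J_\eps r)$, and that
\begin{equation}\label{yos}
0\le F_\eps(r)=F(J_\eps r)+\tfrac\eps2|\nabla F_\eps(r)|^2\le F(r).
\end{equation}
The same holds for $F_\Gamma$. By (A3), $|J_\eps r|\le|r|$ and $\nabla F_\eps(r)\cdot r\ge0$.

The nonlinearities in \eqref{pen} are Lipschitz, and $H^1(Q)$ embeds compactly into $L^2(Q)$ and $L^2(\Sigma)$. The Faedo--Galerkin method therefore provides $u_\eps\in\mathbb X$ with $u_\eps(0)=u_0$ and $\pd_tu_\eps$ weakly continuous in $L^2(\Omega)$, which satisfies \eqref{energy} with $F_\eps,F_{\Gamma,\eps}$ in place of $F,F_\Gamma$, and
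\begin{equation}\label{weakeps}
\int_Q\xi_\eps\cdot\zeta+\int_\Sigma\xi_{\Gamma,\eps}\cdot\zeta=\int_Q\big(\LL(u_\eps,\zeta)+h_\eps\cdot\zeta\big)+\int_\Omega\big(u_1\cdot\zeta(0)-\pd_tu_\eps(T)\cdot\zeta(T)\big)
\end{equation}
for all $\zeta\in H^1(Q)$. Here
\[
\xi_\eps:=\nabla F_\eps(u_\eps),\qquad\xi_{\Gamma,\eps}:=\nabla F_{\Gamma,\eps}(u_\eps),\qquad h_\eps:=f-\pi(u_\eps).
\]
Any solution with these properties may be used. It is a regular solution in $Q$ with $W=F_\eps$. We also set
\[
V_\eps:=F(J_\eps u_\eps),\qquad\ell_\eps:=\LL(u_\eps)-\eps|\xi_\eps|^2 .
\]

\subsection{Uniform estimates}
From now on, constants may depend on the data but not on $\eps$.

\paragraph{First estimate.} The energy inequality, \eqref{yos}, (A6) and Gronwall's lemma give
\begin{equation}\label{first}
\norm{u_\eps}_{\mathbb X}+\norm{F_\eps(u_\eps)}_{L^\infty(0,T;L^1(\Omega))}+\norm{F_{\Gamma,\eps}(u_\eps)}_{L^\infty(0,T;L^1(\Gamma))}\le C .
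\end{equation}
This yields weakly-* convergent subsequences. Fix one, with limit $u$. Along it $u_\eps\to u$ in $C^0([0,T];L^2(\Omega))$ and in $L^2(\Sigma)$, and $h_\eps\to f-\pi(u)$ in $L^2(Q)$. Since $|u_\eps-J_\eps u_\eps|^2\le2\eps F_\eps(u_\eps)$, also $J_\eps u_\eps\to u$ in $L^2(Q)$, and likewise on $\Sigma$. Fatou's lemma gives
\begin{equation}\label{lsc}
\Psi(u)\le\liminf_{\eps\to0}\Big(\int_QV_\eps+\int_\Sigma F_{\Gamma,\eps}(u_\eps)\Big)<\infty .
\end{equation}
Integrating the energy inequality for $u_\eps$ over an arbitrary time interval and using lower semicontinuity in the same way, we obtain \eqref{energy}.

\paragraph{Second estimate.} Taking $\zeta=u_\eps$ in \eqref{weakeps} shows that the nonnegative function $\xi_\eps\cdot u_\eps$ is bounded in $L^1(Q)$. For $\tau\in(0,1)$, the subgradient inequality and (A4) yield
\[
V_\eps\le F((1-\tau)J_\eps u_\eps)+\tau\,\xi_\eps\cdot J_\eps u_\eps\le C_\tau(1+|u_\eps|^2)+\tau\,\xi_\eps\cdot u_\eps .
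\]
As $u_\eps$ converges in $L^2(Q)$ and $\tau$ is arbitrary, we conclude that
\begin{equation}\label{equi}
\{V_\eps\}\text{ is equi-integrable in }Q .
\end{equation}

\paragraph{Third estimate.} Let $\Pi$ be the orthogonal projection onto the linear span $Z$ of $D(F)$, and put $\tilde u_\eps:=\Pi u_\eps$ and $\tilde\xi_\eps:=\Pi\xi_\eps$. Since $J_\eps=J_\eps\Pi$ takes values in $Z$, we have
\[
\tilde\xi_\eps=\nabla F_\eps(\tilde u_\eps),\qquad 2F_\eps(\tilde u_\eps)=2V_\eps+\eps|\tilde\xi_\eps|^2 .
\]
Thus $\tilde u_\eps$ is a regular solution with $W=F_\eps$ and right-hand side $\Pi h_\eps$. It converges weakly in $H^1(Q)$ to $\Pi u=u$.

The function $F$ is bounded on some closed ball of $Z$, with centre $r_0$ and radius $c_0>0$. For $r$ in this ball, $\tilde\xi_\eps\cdot(r-\tilde u_\eps)\le F_\eps(r)\le C$, whence
\[
c_0|\tilde\xi_\eps|\le C+\tilde\xi_\eps\cdot(\tilde u_\eps-r_0).
\]
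Testing the equation for $\tilde u_\eps$ with $\chi(\tilde u_\eps-r_0)$, where $0\le\chi\in C_c^\infty(Q)$, we infer that
\begin{equation}\label{L1}
\{\tilde\xi_\eps\}\text{ is bounded in }L^1_{\rm loc}(Q).
\end{equation}

\subsection{The Lagrangian in the interior}
Both $J_\eps u_\eps$ and $u$ take values in $Z$. We may therefore define
\begin{equation}\label{nu}
\nu_\eps:=\xi_\eps\cdot(J_\eps u_\eps-u)=\xi_\eps\cdot(u_\eps-u)-\eps|\xi_\eps|^2=\tilde\xi_\eps\cdot(\tilde u_\eps-u)-\eps|\tilde\xi_\eps|^2 .
\end{equation}
The subgradient inequality gives $\nu_\eps\ge V_\eps-F(u)$.

\begin{lemma}\label{lem:int}
We have $(\nu_\eps)_+\to0$ in $L^1_{\rm loc}(Q)$.
\end{lemma}
\begin{proof}
Fix a ball $B$ with $4B\subset Q$. It suffices to find, in any subsequence, a further subsequence along which $\int_B(\nu_\eps)_+\to0$. Let $\vartheta\in C_c^\infty(Q)$ be equal to $1$ on $3B$. Then $v_\eps:=\vartheta(\tilde u_\eps-u)$ is bounded in $H^1(\R^n)$ and tends to zero in $L^2$. Let $g_\eps$ be the function of Lemma \ref{lem:trunc} for $G=|Dv_\eps|$. It is bounded in $L^2$.

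Passing to a subsequence, we may assume that $m_j:=\lim_\eps\int\min(g_\eps,j)^2$ exists for every integer $j\ge1$. These numbers increase to a finite limit $m_\infty$. Choose $L_\eps\to\infty$ so slowly that
\[
\int\min(g_\eps,L_\eps)^2\to m_\infty,\qquad L_\eps\norm{v_\eps}_{L^2}^{2/(n+2)}\to0 .
\]
Then $\min(g_\eps,L_\eps)^2$ is equi-integrable, because it exceeds $\min(g_\eps,j)^2$ by a function whose integral tends to $m_\infty-m_j$. Let $O_\eps:=\{g_\eps>L_\eps\}$, let $\delta_\eps$ be the distance to its complement, let $y_\eps$ be the truncation of $v_\eps$, and put $w_\eps:=v_\eps-y_\eps$. We have $|O_\eps|\to0$, and equi-integrability gives $L_\eps^2|O_\eps|\to0$. Lemma \ref{lem:trunc}, with $s=\norm{v_\eps}_{L^2}^{2/(n+2)}$ in \eqref{sup}, shows that
\begin{equation}\label{small}
\norm{y_\eps}_{L^\infty}\to0,\qquad|Dy_\eps|\le C\min(g_\eps,L_\eps),\qquad\int_{O_\eps}\Big(\frac{|w_\eps|^2}{\delta_\eps^2}+|Dy_\eps|^2\Big)\to0 .
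\end{equation}
In particular $w_\eps\to0$ in $L^2(3B)$. By \eqref{L1}, also $j_\eps:=|\tilde\xi_\eps||y_\eps|\to0$ in $L^1(3B)$.

In $3B$ we have $\tilde u_\eps-w_\eps=u+y_\eps$, and \eqref{nu} gives
\begin{equation}\label{Peps}
\PP_\eps:=\tilde\xi_\eps\cdot w_\eps-2F_\eps(\tilde u_\eps)=\nu_\eps-2V_\eps-\tilde\xi_\eps\cdot y_\eps\ge-F(u)-V_\eps-j_\eps .
\end{equation}
By \eqref{equi}, it follows that $\int_{O_\eps\cap3B}(\PP_\eps)_-\to0$. Outside $O_\eps$ we have $w_\eps=0$ and $Dw_\eps=0$ a.e., so that $2F_\eps(\tilde u_\eps)=-\PP_\eps$. Hence the energy density $e_\eps$ of $\tilde u_\eps$ satisfies
\[
e_\eps\le|Du+Dy_\eps|^2+F(u)+V_\eps+j_\eps\qquad\text{a.e.\ in }3B\setminus O_\eps .
\]
The right-hand side is equi-integrable, and therefore
\[
\lim_{\Lambda\to\infty}\limsup_{\eps\to0}\int_{3B\setminus O_\eps}(e_\eps-\Lambda)_+=0 .
\]
We now apply Proposition \ref{prop:key} to $\tilde u_\eps$, with $\theta=|O_\eps|/|B|\to0$. For fixed $\sigma$, \eqref{small} shows that $R_2\to0$. Letting $\eps\to0$ and then $\Lambda\to\infty$, we obtain
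\[
\limsup_{\eps\to0}\int_{O_\eps\cap B}(\PP_\eps)_+\le C\sqrt\sigma .
\]
Since $\sigma$ is arbitrary, the left-hand side is zero. By \eqref{Peps} and \eqref{equi}, $\int_{O_\eps\cap B}(\nu_\eps)_+\to0$. In $B\setminus O_\eps$ we have $\tilde u_\eps-u=y_\eps$, so that $\nu_\eps\le j_\eps$ by \eqref{nu}. This completes the proof.
\end{proof}

Let $0\le\chi\in C_c^1(Q)$ and take $\zeta=\chi(u_\eps-u)$ in \eqref{weakeps}. The terms containing $D\chi$ or $h_\eps$ tend to zero, and $\int\chi\LL(u_\eps,u)\to\int\chi\LL(u)$. By \eqref{nu} we get $\int\chi(\ell_\eps-\LL(u))=\int\chi\nu_\eps+o(1)$. Hence
\begin{equation}\label{interior}
\limsup_{\eps\to0}\int_Q\chi\,\ell_\eps\le\int_Q\chi\,\LL(u).
\end{equation}

\subsection{The Lagrangian near the boundary}
Let $\mathsf d:=\dist(\cdot,\Gamma)$. By (A2) there are $s_0>0$ and $\mathbf N\in C^1(\overline\Omega;\R^d)$ with $\mathbf N=\nabla\mathsf d$ on $\{\mathsf d\le s_0\}$. Let $0<s<\min(s_0,T/2)$. Choose a smooth $k:[0,\infty)\to[0,1]$ that equals $1$ near $0$ and vanishes on $[s,\infty)$. Choose $\phi\in C_c^\infty(0,T)$ with $0\le\phi\le1$, $\phi=1$ on $[s,T-s]$ and $\int|\phi'|\le2$.

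We apply \eqref{stress} to $u_\eps$ in $Q$, with
\[
X(t,x):=\Big(0,\ \phi(t)\,\mathbf N(x)\int_0^{\mathsf d(x)}k\Big).
\]
This field is Lipschitz, vanishes on $\pd Q$, and satisfies $|X|\le Cs$. Its gradient is $\phi\,k(\mathsf d)\,(0,\mathbf N)\otimes(0,\mathbf N)$ up to an error bounded by $Cs(1+|\phi'|)$. Since the energy is bounded uniformly in time,
\[
\int_Q\phi\,k(\mathsf d)\Big(|(\mathbf N\cdot\nabla)u_\eps|^2+\tfrac12\LL(u_\eps)-F_\eps(u_\eps)\Big)\le Cs .
\]
By \eqref{yos}, $\LL(u_\eps)-2F_\eps(u_\eps)=\ell_\eps-2V_\eps$. Consequently,
\[
\int_Q\phi\,k(\mathsf d)\,\ell_\eps\le Cs+2\int_{Q\cap\{\mathsf d<s\}}V_\eps .
\]
Also $\int_Q(1-\phi)\ell_\eps\le Cs$ by \eqref{first}. We add these two bounds to \eqref{interior} with $\chi=\phi(1-k(\mathsf d))$, and let $s\to0$. Thanks to \eqref{equi} we arrive at
\begin{equation}\label{global}
\limsup_{\eps\to0}\int_Q\ell_\eps\le\int_Q\LL(u).
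\end{equation}

\subsection{Passing to the limit}
Let $\zeta\in H^1(Q)$ satisfy $\zeta(T)=0$ and $\Psi(u+\zeta)<\infty$, and put $v:=u+\zeta$. By convexity,
\[
\xi_\eps\cdot(v-u_\eps)\le F(v)-V_\eps-\eps|\xi_\eps|^2,\qquad\xi_{\Gamma,\eps}\cdot(v-u_\eps)\le F_\Gamma(v)-F_{\Gamma,\eps}(u_\eps).
\]
Taking $v-u_\eps$ as test function in \eqref{weakeps}, we obtain
\begin{align*}
&\int_Q\big(\LL(u_\eps,v)-\ell_\eps+h_\eps\cdot(v-u_\eps)\big)+\int_\Omega u_1\cdot\zeta(0)-\int_\Omega\pd_tu_\eps(T)\cdot(u-u_\eps)(T)\\
&\qquad\le\Psi(v)-\int_QV_\eps-\int_\Sigma F_{\Gamma,\eps}(u_\eps).
\end{align*}
The term at time $T$ tends to zero, since $\pd_tu_\eps(T)$ is bounded and $u_\eps(T)\to u(T)$ in $L^2(\Omega)$. Using \eqref{global} on the left and \eqref{lsc} on the right, we get \eqref{VI}. This proves Theorem \ref{thm:exist}.

\appendix
\section{A convex test function and Lipschitz truncation}
We use the theorem of Brenier and McCann \cite{Brenier,McCann} in the following form. Given two compactly supported, absolutely continuous measures of equal mass, the gradient of some convex function pushes the first onto the second, and this gradient is unique almost everywhere with respect to the first measure.

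\begin{lemma}\label{lem:convex}
Let $S\subset\R^n$ be bounded, open and non-empty. There is a convex $\varphi\in C^{1,1}(\R^n)$ with $0\le D^2\varphi\le I$, $|D\varphi|\le C(n)|S|^{1/n}$ and $\tr D^2\varphi\ge\frac12$ a.e.\ in $S$.
\end{lemma}
\begin{proof}
Let $B_R$ be the ball about the origin with $|B_R|=2|S|$, and let $\mathcal D$ be an open ball containing $S+\overline{B_R}$. The set
\[
\mathcal C:=\Big\{\mu\in L^2(\mathcal D):0\le\mu\le1,\ \int\mu\le|S|\Big\}
\]
is convex and weakly compact. For $\mu\in\mathcal C$, the density $\tilde\mu:=\mu+(2|S|-\int\mu)/|\mathcal D|$ is positive on $\mathcal D$ and has mass $|B_R|$. Let $D\psi$ be the Brenier map from $\tilde\mu\,dx$ to the Lebesgue measure on $B_R$. Then $\psi$ is $R$-Lipschitz on $\mathcal D$, and we extend it to a convex $R$-Lipschitz function on $\R^n$.

The resolvent $J:=(I+\pd\psi)^{-1}$ is $1$-Lipschitz. For a Borel set $E$, the set $\{x:x+D\psi(x)\in E\}$ is contained in $J(E)$, and so has measure at most $|E|$. Therefore
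\begin{equation}\label{contract}
\int_{\mathcal D}|\mathsf f(x+D\psi(x))|\,dx\le\norm{\mathsf f}_{L^1(\R^n)}
\end{equation}
for all Borel functions $\mathsf f$. In particular $\mathcal T\mu:=\one_S(x+D\psi(x))$ belongs to $\mathcal C$.

Suppose that $\mu_j\to\mu$ weakly. After normalization, a subsequence of the potentials $\psi_j$ converges locally uniformly to a convex function, and the gradients converge almost everywhere. The limit gradient pushes $\tilde\mu\,dx$ onto the Lebesgue measure on $B_R$, so it equals $D\psi$ a.e.\ in $\mathcal D$. Approximating $\one_S$ in $L^1$ by bounded continuous functions and using \eqref{contract}, we see that $\mathcal T\mu_j\to\mathcal T\mu$ in $L^1$, and hence in $L^2$. Thus $\mathcal T$ is continuous with compact image. By Schauder's theorem it has a fixed point $\mu$.

For the corresponding $\psi$, set $\varphi(z):=\min_x\{\psi(x)+\frac12|z-x|^2\}$. Then $D\varphi(z)=z-J(z)\in\pd\psi(J(z))$, so that $|D\varphi|\le R$ and $0\le D^2\varphi\le I$. Suppose that there is a compact set $E\subset S$ of positive measure on which $D\varphi$ is differentiable and $\tr D^2\varphi<\frac12$. On $E$ we have
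\[
\det DJ=\det(I-D^2\varphi)>2^{-n}>\det D^2\varphi .
\]
The fibres $J^{-1}(x)=x+\pd\psi(x)$ are convex and $DJ$ is invertible on $E$, so $J$ is injective on $E$. The area formula gives $|J(E)|>|D\varphi(E)|$.

On the other hand, $J(E)\subset\mathcal D$. For a.e.\ $x=J(z)\in J(E)$, with $z\in E$, the function $\psi$ is differentiable at $x$. There $D\psi(x)=D\varphi(z)$ and $x+D\psi(x)=z\in S$, whence $\tilde\mu(x)\ge\mu(x)=1$. The transport condition now yields $|D\varphi(E)|\ge\int_{J(E)}\tilde\mu\ge|J(E)|$, a contradiction.
\end{proof}

Let $M$ be the centred Hardy--Littlewood maximal operator, and let $\kappa:=2n/(n+2)\in[1,2)$.

\begin{lemma}\label{lem:trunc}
Let $v\in H^1_{\rm loc}(\R^n;\R^m)$ and $|Dv|\le G\in L^2(\R^n)$. Then $g:=(M(G^\kappa))^{1/\kappa}$ satisfies $g\ge G$ a.e.\ and $\norm g_{L^2}\le C\norm G_{L^2}$. Let $L>0$, $O:=\{g>L\}$ and $\delta:=\dist(\cdot,\R^n\setminus O)$. The set $O$ is open, and $v$ has a Lebesgue value $v^*(z)$ at every $z\notin O$, with
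\begin{equation}\label{sup}
|v^*(z)|\le C\big(s^{-n/2}\norm v_{L^2}+Ls\big)\qquad\text{for all }s>0 .
\end{equation}
There is a Lipschitz map $y$, the truncation of $v$, such that $y=v^*$ outside $O$, $|Dy|\le CL$, $|y|\le\sup_{\R^n\setminus O}|v^*|$, and
\begin{equation}\label{hardy}
\int_O\frac{|v-y|^2}{\delta^2}\le CL^2|O| .
\end{equation}
\end{lemma}
\begin{proof}
The assertions on $g$ and $O$ are standard, as $2/\kappa>1$. Let $z\notin O$. The Sobolev exponent of $\kappa$ is $2$, so by the Sobolev--Poincar\'e inequality the quadratic mean oscillation of $v$ on $B(z,s)$ is at most $CLs$. Summing over dyadic radii, we see that $v^*(z)$ exists and
\begin{equation}\label{camp}
\int_{B(z,s)}|v-v^*(z)|^2\le CL^2s^{n+2}\qquad\text{for all }s>0 .
\end{equation}
This gives \eqref{sup}, and shows that $v^*$ is $CL$-Lipschitz on $\R^n\setminus O$. We extend it componentwise by McShane's theorem. Projecting the values onto the ball of radius $\sup|v^*|$ defines $y$.

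For $z\in O$, apply \eqref{camp} at a nearest point of $\R^n\setminus O$, with $s=2\delta(z)$. Together with the Lipschitz bound for $y$, this gives
\[
\int_{B(z,\delta(z)/2)}\frac{|v-y|^2}{\delta^2}\le CL^2\delta(z)^n .
\]
Since $|O|<\infty$, the function $\delta$ is bounded. By Vitali's lemma, $O$ is covered by balls $B(z_i,\delta(z_i)/2)$ such that the balls $B(z_i,\delta(z_i)/10)\subset O$ are disjoint. Summing over $i$ proves \eqref{hardy}.
\end{proof}

\end{document}
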